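\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\St}{{\rm St}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}
\title[Two random automorphisms of a rooted tree]{Two random automorphisms of a rooted tree generate a subgroup of full Hausdorff dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two Haar-random elements of the iterated wreath product of a finite transitive group almost surely generate a closed subgroup of Hausdorff dimension one, as conjectured by Ab\'ert and Vir\'ag for $p$-adic automorphisms. In fact the logarithm of the index on level $n$ grows at most polynomially in $n$, and one of the two generators can be any prescribed automorphism which fixes no end of the tree.
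\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a set of size $d\ge2$ and $H\le\Sym(X)$ a transitive group. Denote by $\mathcal{T}$ the rooted tree of finite words over $X$, and by $\partial\mathcal{T}$ its space of ends. The \emph{iterated wreath product} $W=W(H)$ consists of the automorphisms of $\mathcal{T}$ whose local action at every vertex lies in $H$. It is a profinite group, and so carries a Haar probability measure. For $H=\Sym(X)$ it is the full automorphism group of $\mathcal{T}$. For $H=C_p$, cyclic of prime order $p=d$, it is the group of \emph{$p$-adic automorphisms}.

Given a closed subgroup $G\le W$, write $G_n$ for the finite group it induces on the $n$-th level $X^n$. By \cite{Abe,BS}, the \emph{Hausdorff dimension} of $G$, for the metric in which the $n$-th level stabilizer has diameter $1/|W_n|$, is
\[
\dim G=\liminf_{n\to\infty}\frac{\log|G_n|}{\log|W_n|}.
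\]
Since $\log|W_n|$ is of order $d^n$, we have $\dim G=1$ exactly when $\log|W_n:G_n|=o(d^n)$.

Dixon \cite{Dix} proved that two random permutations of a large finite set generate the alternating or the symmetric group with high probability. For rooted trees the picture depends on $H$. When $H$ is non-abelian simple, two random elements topologically generate $W$ with positive probability, by work of Bhattacharjee \cite{Bha} and Quick \cite{Qui}; see \cite{Bon,DL} for generation results with general perfect $H$. When $H$ is not perfect, $W$ is not topologically finitely generated, and one asks instead how large a randomly generated subgroup is.

Ab\'ert and Vir\'ag \cite{AV} proved that \emph{three} independent Haar-random elements of $W(C_p)$ almost surely generate a closed subgroup of dimension one. They conjectured that \emph{two} elements suffice, which would be the analogue of Dixon's theorem. Particular $2$-generated groups of dimension one acting on the binary tree were constructed by Siegenthaler \cite{Sie}. To our knowledge the conjecture itself has remained open. We prove it here for every $H$, with the error term $o(d^n)$ replaced by a polynomial in $n$, and with only one of the two generators random.

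\begin{theorem}\label{main}
There is a constant $C$, depending only on $H$, with the following property. Let $a\in W$ be an element with no fixed point in $\partial\mathcal{T}$. Then for almost every $b\in W$, the group $G=\overline{\langle a,b\rangle}$ satisfies
\begin{equation}\label{eq:main}
\log|W_n:G_n|\le n^{C}\quad\mbox{for all sufficiently large }n.
\end{equation}
In particular $\dim G=1$. If $H$ is perfect, then $G$ is open in $W$ for almost every $b$. The same conclusions hold for almost every pair $(a,b)\in W\times W$.
\end{theorem}

If $H$ is not perfect, then (\ref{eq:main}) is optimal up to the value of $C$. Indeed, the abelianization of $W_n$ is $(H^{\rm ab})^n$, so every $2$-generated subgroup has index at least $|H^{\rm ab}|^{n-2}$. For $H=C_p$, the group $W_n$ is a Sylow $p$-subgroup of the symmetric group of degree $N=p^n$, and its order is exponential in $N$. By the theorem, two random elements of it generate a subgroup of index at most $\exp((\log N)^{O(1)})$ with probability tending to one.

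The element $a$ may have finite order. This part of the statement is a counterpart of the theorem of Babai and Hayes \cite{BH} on generating the symmetric group with one prescribed and one random permutation. Some assumption on $a$ is necessary. Suppose that $a$ fixes the whole subtree below a vertex $v\in X^j$. With probability $d^{-j}$ the element $b$ fixes $v$; in that case $G$ acts below $v$ as a procyclic group, and $\dim G\le1-d^{-j}$.

We deduce Theorem \ref{main} from a structural statement about the finite quotients. The \emph{rigid stabilizer} $R_n(v)$ of a vertex $v$ is the group of elements of $W_n$ which move only descendants of $v$.

\begin{proposition}\label{contain}
There is a constant $C_0$, depending only on $H$, such that the following holds for every $a\in W$ with no fixed point in $\partial\mathcal{T}$ and almost every $b\in W$. For all sufficiently large $n$, the group $G=\overline{\langle a,b\rangle}$ satisfies
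\[
[R_n(v),R_n(v)]\le G_n\quad\mbox{for every vertex }v\mbox{ of level }\lceil C_0\log n\rceil.
\]
\end{proposition}

The statement and the strategy of its proof are modelled on Zheng's work \cite{Zheng} on invariant random subgroups of Neretin groups. Her starting point is that if an element carries one subtree onto a disjoint one, then conjugating it by the rigid stabilizer of either subtree translates the induced map between them. A random conjugate therefore has uniformly distributed restrictions. She uses conjugation invariance twice in finite sub-quotients: to show that the action on one subtree is large \cite[Lemma 2.1]{Zheng}, and to rule out a pairing between the actions on two disjoint sets \cite[Lemma 2.2]{Zheng}. Combined with estimates in finite symmetric groups and the Borel--Cantelli lemma, this yields containment of derived subgroups of rigid stabilizers.

We follow the same steps, but conjugation invariance of the whole subgroup cannot be enough here: since $W$ is compact, a random conjugate of \emph{any} closed subgroup is an invariant random subgroup. Instead we conjugate the generator $a$ alone, which does not change the law of the conjugacy class of $G$. The difficulty is that a word in $a$ and $b$ which fixes two given vertices may use each of the resulting random variables many times, at both vertices. The main new ingredient, Lemma \ref{loops}, produces many words each of which uses a new variable exactly once at the first vertex, and uses none of these variables at the second. It follows that, for any two vertices of a suitable level $\ell\asymp\log n$, the group $G$ acts independently on the two subtrees all the way down to level $n$. Iterated commutators then isolate a single subtree. The argument is elementary and does not use the classification of finite simple groups.

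The exponent $C$ given by the proof is large. It would be interesting to find the true growth rate of $\log|W_n:G_n|$, already for the binary tree.

\subsection*{Organization of the paper}
Section \ref{sec:count} contains the counting lemma, which applies to arbitrary finite Schreier graphs. Section \ref{sec:prelim} collects facts on iterated wreath products. In Section \ref{sec:events} we introduce joint sections and the events used in the proof. Theorem \ref{main} is derived from Proposition \ref{contain} in Section \ref{sec:deduce}. Sections \ref{sec:orbits} and \ref{sec:gen} give two auxiliary probability estimates, and Proposition \ref{contain} is proved in Section \ref{sec:proof}.

\section{A counting lemma for Schreier graphs}\label{sec:count}

Groups act on the right. Let $a,b$ be permutations of a finite set $Y$. Their \emph{Schreier graph} has, for each $y\in Y$, an $a$-edge from $y$ to $y\cdot a$ and a $b$-edge from $y$ to $y\cdot b$. A word in $a^{\pm1},b^{\pm1}$ together with a starting point determines a path, in which inverse letters traverse edges backwards.

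We also let $a,b$ act diagonally on ordered pairs of distinct points of $Y$. Call such a pair $(x,y)$ \emph{admissible} if $x\neq y\cdot a$.

\begin{lemma}[Independent loops Lemma]\label{loops}
Suppose $a$ has no fixed point in $Y$. Let $\Lambda$ be an orbit of $\langle a,b\rangle$ on ordered pairs of distinct points, let $O\subseteq Y$ be its projection to the first coordinate, and let $q$ be the number of cycles of $b$ on $O$. Assume that at least a quarter of the pairs in $\Lambda$ are admissible, and that
\begin{equation}\label{eq:long}
|O|\ge256\,q\log_2|\Lambda|.
\end{equation}
Then there exist a pair $(x,y)\in\Lambda$, an integer $r\ge|O|/(128q)$, distinct points $z_1,\ldots,z_r\in Y$ and words $w_1,\ldots,w_r$ fixing both $x$ and $y$, such that for each $i$:
\begin{enumerate}
\item[(i)] exactly one step of the path of $w_i$ from $x$ is along an $a$-edge incident to $z_i$, and no step is along an $a$-edge incident to $z_j$ with $j>i$;
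\item[(ii)] no step of the path of $w_i$ from $y$ is along an $a$-edge incident to any of $z_1,\ldots,z_r$.
\end{enumerate}
\end{lemma}

The proof inserts $a$-edges into the Schreier graph on $\Lambda$ in stages. The edges which join different components are counted by the small-to-large argument familiar from union-find algorithms.

\begin{proof}
Given $A\subseteq Y$, call a pair $(x,y)\in\Lambda$ \emph{usable} if $x\in A$ and none of $x\cdot a$, $y$, $y\cdot a$ lies in $A$. For an admissible pair these three points are different from $x$. Hence for a uniformly random $A$ such a pair is usable with probability at least $1/16$. Fix a set $A=\{x_1,\ldots,x_k\}$ for which at least $|\Lambda|/64$ pairs are usable.

For $0\le t\le k$, let $\Lambda_t$ be the subgraph of the Schreier graph on $\Lambda$ which consists of all vertices, all $b$-edges, and those $a$-edges whose tail is a usable pair with first coordinate in $\{x_1,\ldots,x_t\}$. An edge of $\Lambda_t$ which is not in $\Lambda_{t-1}$ is said to be added at time $t$. Call it \emph{closing} if its endpoints lie in the same component of $\Lambda_{t-1}$, and \emph{merging} otherwise.

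Let $Z$ be a cycle of $b$ on $\Lambda$. The first projection maps $Z$ onto a cycle of $b$ on $O$, and all fibres of this map have the same size, which we denote by $\omega(Z)$. Every point of $O$ has exactly $|\Lambda|/|O|$ preimages in $\Lambda$. Counting the preimages of one point from each cycle of $b$ on $O$, we get
\begin{equation}\label{eq:winding}
\sum_Z\omega(Z)=\frac{q|\Lambda|}{|O|}.
\end{equation}
The tail of an edge added at time $t$ has first coordinate $x_t$, and its head has first coordinate $x_t\cdot a$. So at most $\omega(Z)$ of the edges added at time $t$ have their tail in $Z$, and at most $\omega(Z)$ have their head in $Z$.

For each merging edge added at time $t$, choose an endpoint whose component in $\Lambda_{t-1}$ has no more vertices than that of the other endpoint. Charge the edge to the cycle $Z$ containing the chosen endpoint. Whenever $Z$ is charged at time $t$, its component in $\Lambda_t$ is at least twice as large as its component in $\Lambda_{t-1}$. Thus $Z$ is charged at no more than $\log_2|\Lambda|$ different times, and by at most $2\omega(Z)$ edges at each of them. By (\ref{eq:winding}) and (\ref{eq:long}), the number of merging edges is at most
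\[
2\log_2|\Lambda|\cdot\frac{q|\Lambda|}{|O|}\le\frac{|\Lambda|}{128}.
\]

It follows that there are at least $|\Lambda|/128$ closing edges. By (\ref{eq:winding}) again, some cycle $Z$ contains the tails of at least $\omega(Z)|O|/(128q)$ of them. Hence there are times $t_1<\cdots<t_r$, with $r\ge|O|/(128q)$, such that a closing edge $e_i$ with tail in $Z$ is added at time $t_i$.

Fix $(x,y)\in Z$ and put $z_i=x_{t_i}$. Let $w_i$ be the word read along the following closed path: go from $(x,y)$ along $Z$ to the tail of $e_i$, cross $e_i$, and return to $(x,y)$ inside $\Lambda_{t_i-1}$. This is possible because $e_i$ is closing. By the definition of a usable pair, the first projection of an edge added at time $t$ is incident to exactly one point of $A$, namely $x_t$, while its second projection is incident to no point of $A$. Properties (i) and (ii) follow.
\end{proof}

\section{Preliminaries on iterated wreath products}\label{sec:prelim}

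Denote by $\pi_n:W\to W_n$ the projection. For $g\in W$ and a vertex $v$, the \emph{section} $g|_v\in W$ is defined by $(vw)\cdot g=(v\cdot g)(w\cdot g|_v)$ for all words $w$ over $X$. Sections satisfy
\begin{equation}\label{eq:section}
(gh)|_v=g|_v\,h|_{v\cdot g},\qquad g^{-1}|_v=(g|_{v\cdot g^{-1}})^{-1}.
\end{equation}
In the Schreier graph of $a,b\in W$ on $X^\ell$, label the $a$-edge and the $b$-edge with tail $v$ by $a|_v$ and $b|_v$ respectively. By (\ref{eq:section}), the section at $v$ of a word in $a^{\pm1},b^{\pm1}$ is the product of the labels along its path from $v$, a label being inverted when its edge is traversed backwards.

The map $g\mapsto(\pi_\ell(g),(g|_v)_{v\in X^\ell})$ identifies the Haar measure of $W$ with a product measure. That is, for Haar-random $g$, the sections on level $\ell$ are independent Haar-random elements of $W$, and they are independent of $\pi_\ell(g)$.

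An element of $W_m$ has sections in $W_{m-j}$ at the vertices of level $j\le m$. Write $\St_m(j)$ for the kernel of $W_m\to W_j$, and $K_m(j)$ for its derived subgroup. Then
\[
\St_m(j)=\prod_{v\in X^j}R_m(v),\qquad K_m(j)=\prod_{v\in X^j}[R_m(v),R_m(v)],
\]
and $g\mapsto g|_v$ is an isomorphism $R_m(v)\to W_{m-j}$.

Since $W_m=W_{m-1}^X\rtimes H$ and $H$ is transitive, induction on $m$ gives the following facts. The group $W_m$ is transitive on $X^m$. It is generated by $m$ copies of $H$. Its composition factors are composition factors of $H$, and its abelianization is $(H^{\rm ab})^m$. In particular, for $1\le j\le m$,
\begin{equation}\label{eq:indexK}
\log|W_m:K_m(j)|=\log|W_j|+d^j(m-j)\log|H^{\rm ab}|\le m\,d^j\log|H|.
\end{equation}

The first part of the next lemma is the classical double commutator argument.

\begin{lemma}\label{normal}
{\rm (i)} A normal subgroup of $W_m$ which is not contained in $\St_m(j)$ contains $K_m(j)$.

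{\rm (ii)} If $j+3\le m$, then $[K_m(j),K_m(j)]\ge K_m(j+3)$.
\end{lemma}

\begin{proof}
(i) Let $N$ be the subgroup and let $g\in N$ move a vertex $v\in X^j$. For $h,k\in R_m(v)$, the element $g^{-1}hg$ lies in $R_m(v\cdot g)$, so it commutes with $h$ and $k$. Hence $[h^{-1},k]=[h^{-1}g^{-1}hg,k]\in N$. Thus $N$ contains the derived subgroup of $R_m(v)$, and by transitivity on $X^j$ it contains $K_m(j)$.

(ii) Fix distinct $x,x'\in X$. For every $k\in W_2$, the element of $W_2^X\le W_3$ with coordinates $k^{-1}$ at $x$, $k$ at $x'$ and $1$ elsewhere is a commutator in $W_3$. Since $W_2$ is not abelian, these elements do not all commute. So the second derived subgroup of $W_3$ is non-trivial. Therefore the second derived subgroup of $W_{m-j}$ is not contained in $\St_{m-j}(3)$, and by (i) it contains $K_{m-j}(3)$. Now take the product over the vertices of level $j$.
\end{proof}

\section{Joint sections and events in finite quotients}\label{sec:events}

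Let $n=\ell+m$ with $\ell,m\ge1$, and let $L\le W_n$. For distinct $u,v\in X^\ell$, the \emph{joint section group} is
\[
J_{u,v}(L)=\left\{(g|_u,g|_v):\ g\in L,\ u\cdot g=u,\ v\cdot g=v\right\}\le W_m\times W_m.
\]
If $h\in L$, then by (\ref{eq:section}) the group $J_{u\cdot h,v\cdot h}(L)$ is the conjugate of $J_{u,v}(L)$ by $(h|_u,h|_v)$. So whether this group equals $W_m\times W_m$, and whether it projects onto a given factor, depend only on the $L$-orbit of $(u,v)$.

The following lemma reduces containment of rigid stabilizers to a condition on pairs. Passing from pairs of factors to a whole product by iterated commutators is a well-known device, see \cite{Rib,BM}. We arrange the commutators in a balanced way, so that only $O(\ell)$ levels are lost.

\begin{lemma}\label{pairs}
Put $j(\ell)=2\ell+1+3\lceil\ell\log_2d\rceil$ and assume $j(\ell)\le n$. If $J_{u,v}(L)=W_m\times W_m$ for all distinct $u,v\in X^\ell$, then $L\ge K_n(j(\ell))$.
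\end{lemma}

\begin{proof}
Let $B=L\cap\St_n(\ell)$ and fix $u\in X^\ell$. For $v\in X^\ell\setminus\{u\}$, let $M_v$ consist of the elements of $L$ which fix $u$ and $v$ and have trivial section at $v$. Put $N_v=M_v\cap B$. This subgroup is normal in $B$. It is also normal in $M_v$, of index at most $|W_\ell|$.

By assumption, $g\mapsto g|_u$ maps $M_v$ onto $W_m$. So the image of $N_v$ is a normal subgroup of $W_m$ of index at most $|W_\ell|<|W_{\ell+1}|$. It is therefore not contained in $\St_m(\ell+1)$, and by Lemma \ref{normal}(i) it contains $K_m(\ell+1)$.

Let $t=\lceil\ell\log_2d\rceil$. Make a list of length $2^t$ whose entries are the groups $N_v$, $v\ne u$, each occurring at least once. Divide the list into pairs, replace each pair by its commutator subgroup, and repeat. After $t$ rounds a single normal subgroup $N$ of $B$ remains. It is contained in every $N_v$, hence in $R_n(u)$. By Lemma \ref{normal}(ii), its image under $g\mapsto g|_u$ contains $K_m(\ell+1+3t)$. Thus $L$ contains $K_n(j(\ell))\cap R_n(u)$. As $u$ ranges over $X^\ell$, these subgroups generate $K_n(j(\ell))$.
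\end{proof}

Next we define the event on which Lemma \ref{loops} can be applied. Let $\lambda$ be the average number of cycles on $X$ of an element of $H$. Since $H$ is non-trivial, $\lambda<d$. Fix a number $\kappa$, depending only on $H$, with $1<\kappa<d/\lambda$. Write $q_\ell$ for the number of cycles of $b$ on $X^\ell$. We say that level $\ell$ is \emph{regular} for the pair $(a,b)$ if
\begin{enumerate}
\item[(R1)] $a$ has no fixed point in $X^\ell$;
\item[(R2)] every orbit of $\langle a,b\rangle$ on $X^\ell$ has size at least $\kappa^\ell q_\ell$;
\item[(R3)] in every orbit of $\langle a,b\rangle$ on ordered pairs of distinct points of $X^\ell$, at least a quarter of the pairs are admissible.
\end{enumerate}
Regularity depends only on $\pi_\ell(a)$ and $\pi_\ell(b)$, and it is preserved when $a$ and $b$ are conjugated simultaneously.

\section{Proof of Theorem \ref{main} given Proposition \ref{contain}}\label{sec:deduce}

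\begin{proof}[Proof of Theorem \ref{main}]
Let $j_n=\lceil C_0\log n\rceil$. By Proposition \ref{contain}, for almost every $b$ we have $G_n\ge K_n(j_n)$ for all large $n$. Then (\ref{eq:indexK}) gives
\[
\log|W_n:G_n|\le n\,d^{j_n}\log|H|\le\left(d\log|H|\right)n^{1+C_0\log d}.
\]
This proves (\ref{eq:main}) with $C=2+C_0\log d$, and it follows that $\dim G=1$.

Suppose $H$ is perfect. Then every $W_m$ is perfect, so $K_n(j_n)=\St_n(j_n)$. For large $n$ the group $G_n$ therefore contains $\St_n(n-1)$, which means that $|W_n:G_n|=|W_{n-1}:G_{n-1}|$. The indices are thus bounded. Since $G$ is closed, it has finite index in $W$ and is open.

Finally, let $a$ be Haar-random. Its fixed vertices form a Galton--Watson tree, whose offspring distribution is the number of fixed points of a uniform element of $H$. This distribution has mean one, because $H$ is transitive, and it is not constant. So the tree is finite, and $a$ fixes no end, almost surely. The statement for almost every pair follows from Fubini's theorem.
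\end{proof}

\section{Orbits of the pair versus cycles of a random automorphism}\label{sec:orbits}

In this section we show that all deep levels are regular. The first two steps of the proof adapt arguments of \cite{AV}, where the orbits of independent Haar-random elements are described by branching processes. The observation that loops with edges of their own have independent Haar-random sections is also taken from there.

\begin{lemma}\label{regular}
Let $a\in W$ have no fixed point in $\partial\mathcal{T}$, and let $b$ be Haar-random. Almost surely, all sufficiently large levels are regular for $(a,b)$.
\end{lemma}

\begin{proof}
By compactness there is a level $\ell_0$ on which $a$ fixes no vertex. So (R1) holds for all $\ell\ge\ell_0$.

\emph{Cycles of $b$.} Condition on $\pi_\ell(b)$, and consider a cycle of length $k$ through $v\in X^\ell$. The cycles on level $\ell+1$ lying below it correspond to the cycles of $\pi_1(b^k|_v)$, and this element is uniform in $H$. Hence $\EE q_\ell=\lambda^\ell$. By Markov's inequality and the Borel--Cantelli lemma, almost surely
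\begin{equation}\label{eq:cycles}
q_\ell\le\ell^2\lambda^\ell\quad\mbox{for all large }\ell.
\end{equation}

\emph{Orbits of $\langle a,b\rangle$.} Let $\ell\ge\ell_0$ and condition on $\pi_\ell(b)$. Let $O\subseteq X^\ell$ be an orbit of size $k$, choose $v\in O$, and put
\[
H_O=\left\{\pi_1(\gamma|_v):\ \gamma\in\langle a,b\rangle,\ v\cdot\gamma=v\right\}\le H.
\]
If the orbits of $H_O$ on $X$ have sizes $d_1,d_2,\ldots$, then the orbits on level $\ell+1$ lying below $O$ have sizes $kd_1,kd_2,\ldots$.

We have $k\ge2$, and $a$ has at most $k/2$ cycles on $O$. Take a spanning tree of the Schreier graph on $O$ which contains all but one edge of every cycle of $a$. It contains at most $k/2-1$ of the $b$-edges, so at least $k/2+1\ge2$ of the $b$-edges lie outside it. Each of these gives a closed path at $v$ which crosses that edge once and otherwise stays in the tree. The sections at $v$ of the corresponding words are independent and Haar-random. Thus $H_O$ contains at least $k/2+1$ independent uniform elements of $H$.

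In particular, the expected number of fixed points of $H_O$ is at most $d\cdot d^{-2}\le1/2$. Choose $s>0$ with $d2^{-s}\le1/4$. Then $\EE\sum_id_i^{-s}\le3/4$, and by induction on $\ell$,
\begin{equation}\label{eq:potential}
\EE\Big[\sum_{O\subseteq X^\ell}|O|^{-s}\Big]\le d^{\ell_0}(3/4)^{\ell-\ell_0},
\end{equation}
where the sum runs over the orbits on level $\ell$. Moreover, a union bound over the proper subgroups of $H$ shows that the conditional probability of $H_O\neq H$ is at most $C'2^{-k/2}\le C''k^{-s}$, where $C',C''$ depend only on $H$.

Together with (\ref{eq:potential}), this shows that the expected number of orbits $O$ with $H_O\ne H$, summed over all levels $\ell\ge\ell_0$, is finite. So almost surely there is a level $\ell_1$ from which on no orbit splits, and
\begin{equation}\label{eq:orbits}
|O|\ge d^{\ell-\ell_1}\quad\mbox{for every orbit }O\subseteq X^\ell,\ \ell\ge\ell_1.
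\end{equation}
Since $\kappa\lambda<d$, the bounds (\ref{eq:cycles}) and (\ref{eq:orbits}) give (R2) for large $\ell$.

\emph{Admissible pairs.} Let $f_\ell$ be the number of $y\in X^\ell$ with $y\cdot ab=y\cdot ba$. For $\ell\ge\ell_0$, the vertices $y$ and $y\cdot a$ have different ancestors on level $\ell_0$. Condition on $\pi_{\ell_0}(b)$ and on the section of $b$ at the ancestor of $y$. Then $y\cdot ba$ is determined, while $y\cdot ab$ is uniform on a set of $d^{\ell-\ell_0}$ vertices. Hence $\EE f_\ell\le d^{\ell_0}$, and almost surely $f_\ell\le\ell^2$ for all large $\ell$.

Let $\Lambda$ be an orbit on ordered pairs of distinct points of $X^\ell$. A non-admissible pair has the form $(y\cdot a,y)$, and its image under $b$ is admissible unless $y\cdot ab=y\cdot ba$. So $\Lambda$ contains at least $(|\Lambda|-f_\ell)/2$ admissible pairs. By (\ref{eq:orbits}) we have $|\Lambda|\ge d^{\ell-\ell_1}\ge2f_\ell$ for large $\ell$, and (R3) follows.
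\end{proof}

\section{Random generation of the finite quotients}\label{sec:gen}

We need to know that polynomially many random elements generate $W_m$ with very high probability. For $H=C_p$ this is immediate, since the Frattini quotient of $W_m$ is $C_p^m$. In general it follows from Lubotzky's theorem \cite{Lub}, which uses the classification of finite simple groups. We give a direct proof of a bound which is enough for our purposes.

\begin{lemma}\label{generate}
Let $h$ be the length of a chief series of $H$. There is a constant $C_1$, depending only on $H$, such that $r$ independent uniform elements of $W_m$ fail to generate $W_m$ with probability at most
\[
C_1\,m\,d^{2m}\,2^{-\lfloor r/(hm)\rfloor}.
\]
\end{lemma}

\begin{proof}
Let $H=H_0>H_1>\cdots>H_h=1$ be a chief series. For $0\le i<m$ and $0\le k\le h$, consider the subgroup of elements of $\St_m(i)$ whose local actions on level $i$ all lie in $H_k$. These subgroups are normal in $W_m$. They form a series with $hm$ factors, each of the form
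\[
V=(H_k/H_{k+1})^{X^i}.
\]
Put $s=\lfloor r/(hm)\rfloor$; we may assume $s\ge1$. We go down the series, using $s$ new random elements for each factor.

Let $V=N/N^+$ be the current factor. Suppose that the group $L$ generated by the elements used so far satisfies $LN=W_m$, as is the case at the start. Choose representatives in $L$ for the cosets of $N$. Dividing the $s$ new elements by their representatives, we obtain $s$ independent uniform elements of $N$, and hence of $V$. Let $L^+$ be the group generated by $L$ and the new elements. We bound the probability that $L^+\cap N$ does not map onto $V$. When it does, $L^+N^+=W_m$ and we can continue.

Suppose $V$ is non-abelian. Then $V\cong S^e$, where $S$ is a non-abelian simple group with $|S|\le|H|$, and $e\le|H|d^m$. By \cite{Hall}, $s$ elements generate $S^e$ if and only if each of their $e$ coordinate tuples generates $S$ and no two of these tuples differ by an automorphism of $S$. If $S$ has $\sigma$ subgroups, the probability of failure is therefore at most
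\[
e\,\sigma\,2^{-s}+e^2\,|{\rm Aut}(S)|\,|S|^{-s}.
\]

Suppose $V$ is abelian. Then $N$ acts trivially on $V$ by conjugation. The image of $L^+\cap N$ is invariant under $L$, so it is a $W_m$-submodule. The module $V$ is generated by any non-trivial element supported in a single coordinate, because $H_k/H_{k+1}$ is a chief factor of $H$ and $W_m$ is transitive on $X^i$. Hence for each simple module $U$ there are at most $|U|$ module homomorphisms $V\to U$, and so at most $|U|$ maximal submodules with quotient $U$. At most $\log_2|V|\le d^m\log_2|H|$ isomorphism types $U$ occur. The probability that our $s$ elements lie in a common maximal submodule is therefore at most
\[
\sum_U|U|^{1-s}\le2^{1-s}d^m\log_2|H|.
\]

In both cases the probability of failure is at most $C'd^{2m}2^{-s}$, where $C'$ depends only on $H$. Summing over the $hm$ factors gives the statement.
\end{proof}

\section{Containment of rigid stabilizers}\label{sec:proof}

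Fix $a\in W$ with no fixed point in $\partial\mathcal{T}$. Let $b$ and $g$ be independent Haar-random elements of $W$, and put
\[
c=g^{-1}ag,\qquad L_n=\pi_n(\langle c,b\rangle).
\]
The pair $(c,b)$ is conjugate to $(a,gbg^{-1})$, and $gbg^{-1}$ is Haar-random. So any event which is invariant under simultaneous conjugation has the same probability for $(c,b)$ as for $(a,b)$. This applies to regularity of levels, and to containment of the normal subgroups $K_n(j)$.

Given $n$, let $\ell=\ell(n)$ be the least integer with $\kappa^\ell\ge128n^3$, and let $m=n-\ell$. Then $\ell(n)$ tends to infinity and $\ell(n)=O(\log n)$. Denote by $\mathcal{R}_n$ the event that level $\ell(n)$ is regular for $(c,b)$.

\begin{lemma}\label{joint}
For all sufficiently large $n$ and all distinct $u,v\in X^\ell$,
\[
\PP\left(\mathcal{R}_n\mbox{ holds and }J_{u,v}(L_n)\ne W_m\times W_m\right)\le2^{-n}.
\]
\end{lemma}

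\begin{proof}
Condition on $b$ and $\pi_\ell(g)$. These determine the Schreier graph of $(c,b)$ on $X^\ell$, and in particular whether $\mathcal{R}_n$ holds. Assume that it does. For $z\in X^\ell$ put $\tau_z=g|_{z\cdot g^{-1}}$. Under the conditioning, the elements $\tau_z$ are independent and Haar-random. By (\ref{eq:section}),
\begin{equation}\label{eq:conj}
c|_z=\tau_z^{-1}\;a|_{z\cdot g^{-1}}\;\tau_{z\cdot c},
\end{equation}
where the middle factor is determined by the conditioning. So the label of a $c$-edge involves only the variables at its two distinct endpoints, each exactly once. The labels of the $b$-edges are determined.

Let $\Lambda$ be the orbit of $(u,v)$. For large $n$ we have
\[
256\log_2|\Lambda|\le512\,\ell\log_2d\le128n^3\le\kappa^\ell.
\]
By (R1)--(R3), Lemma \ref{loops} applies to the permutations $c,b$ of $X^\ell$ and the orbit $\Lambda$. It gives a pair $(x,y)\in\Lambda$, points $z_i$, and words $w_i$ in $c^{\pm1},b^{\pm1}$, which we choose as functions of the Schreier graph. There are at least $n^3$ words, and we keep the first $r=n^3$. Put
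\[
\xi_i=\pi_m(w_i|_x),\qquad\eta_i=\pi_m(w_i|_y),
\]
so that $(\xi_i,\eta_i)\in J_{x,y}(L_n)$.

Condition further on all $\tau_z$ with $z\notin\{z_1,\ldots,z_r\}$. By property (ii) of Lemma \ref{loops} and (\ref{eq:conj}), this determines $\eta_1,\ldots,\eta_r$. By property (i),
\[
w_i|_x=p_i\,\tau_{z_i}^{\pm1}\,p_i',
\]
where $p_i$ and $p_i'$ depend only on the conditioned variables and on $\tau_{z_1},\ldots,\tau_{z_{i-1}}$. Revealing $\tau_{z_1},\ldots,\tau_{z_r}$ in this order, we see that $\xi_1,\ldots,\xi_r$ are independent and uniform in $W_m$, and that they are independent of $(\eta_1,\ldots,\eta_r)$.

By Lemma \ref{generate}, the first projection of $J_{x,y}(L_n)$, and hence that of $J_{u,v}(L_n)$, fails to be onto with probability at most
\[
\epsilon_n=C_1\,n\,d^{2n}\,2^{-\lfloor n^2/h\rfloor}.
\]
The same argument applied to the pair $(v,u)$ gives the same bound for the second projection.

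Suppose both projections are onto but $J_{x,y}(L_n)\ne W_m\times W_m$. By Goursat's lemma there are a simple group $S$, possibly abelian, and epimorphisms $\psi_1,\psi_2:W_m\to S$ such that $\psi_1(\xi)=\psi_2(\eta)$ for all $(\xi,\eta)\in J_{x,y}(L_n)$. In particular
\[
\psi_1(\xi_i)=\psi_2(\eta_i)\quad\mbox{for }1\le i\le r.
\]
For a fixed triple $(S,\psi_1,\psi_2)$ these equations hold with probability $|S|^{-r}\le2^{-r}$. The group $S$ is a composition factor of $H$, and $W_m$ is generated by $m|H|$ elements. So there are at most $|H|^{2n|H|+1}$ triples.

Altogether, the conditional probability that $J_{u,v}(L_n)\neq W_m\times W_m$ is at most
\[
2\epsilon_n+|H|^{2n|H|+1}\,2^{-n^3},
\]
which is less than $2^{-n}$ for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{contain}]
For large $n$ we have $j(\ell(n))\le n$, where $j(\ell)$ is as in Lemma \ref{pairs}. By that lemma, Lemma \ref{joint} and a union bound over the pairs $(u,v)$,
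\[
\PP\left(\mathcal{R}_n\mbox{ holds and }L_n\not\ge K_n(j(\ell(n)))\right)\le d^{2\ell(n)}\,2^{-n}.
\]
The right-hand side is summable, since $\ell(n)=O(\log n)$. By Lemma \ref{regular}, almost surely $\mathcal{R}_n$ holds for all large $n$. The Borel--Cantelli lemma now shows that almost surely $L_n\ge K_n(j(\ell(n)))$ for all large $n$.

Choose $C_0$, depending only on $d$ and $\kappa$, such that $j(\ell(n))\le C_0\log n$ for large $n$. The groups $K_n(j)$ decrease as $j$ increases. So almost surely $L_n\ge K_n(\lceil C_0\log n\rceil)$ for all large $n$. This event is invariant under simultaneous conjugation, and therefore it also has probability one for the pair $(a,b)$.
\end{proof}

\end{document}
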